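\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{{\mathbf K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
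\newtheorem{remark}[Theorem]{Remark}

\begin{document}
\title[Time decay for planar magnetic fields]{Time decay of planar Schr\"odinger flows with an arbitrary magnetic field of finite total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp $L^1\to L^\infty$ time decay for the electromagnetic Schr\"odinger flow in the plane, when the magnetic field $B$ is any finite signed measure and the electric potential $V$ is nonnegative and integrable. The constant depends only on the scale invariant quantity $\|B\|+\|V\|_{L^1}$. No smallness, symmetry, smoothness or spectral condition is assumed. In particular, the estimate holds for any finite number of Aharonov--Bohm solenoids, uniformly in their positions. The proof starts from a representation formula for the resolvent as a sum over polygonal paths.
\end{abstract}
\maketitle

\section{Introduction and statements of the results}

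We study the decay in time of solutions to
\begin{equation}\label{prob}
iu_t=Hu,\qquad H=(-i\nabla-A)^2+V,\qquad x\in\R^2 .
\end{equation}
The magnetic field $B=\curl A$ is a finite signed measure, with total variation $\|B\|$, and we assume only that
\begin{equation}\label{hyp}
V\geq0,\qquad \|B\|+\|V\|_{L^1}\leq M .
\end{equation}
We use the gauge $A=\K*B$, where $\K(x)=x^\perp/(2\pi|x|^2)$ and $x^\perp=(-x_2,x_1)$. The operator $H$ is defined by its quadratic form in Section \ref{sec:setting}. Both norms in \eqref{hyp} are invariant under the scaling of the equation.

When $B=V=0$, the explicit kernel of the flow gives
\begin{equation}\label{decay}
\|e^{-itH}f\|_{L^\infty}\leq C|t|^{-1}\|f\|_{L^1}.
\end{equation}
For electric potentials, estimates of this kind have a long history, see \cite{JSS}. In dimension three they hold in a scale invariant class, by the work of Rodnianski and Schlag \cite{RS} and of Beceanu and Goldberg \cite{BG}. In the plane, Schlag \cite{Sc} proved \eqref{decay} on the continuous subspace when $|V|\lesssim\jb{x}^{-3-\e}$ and zero energy is regular.

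A magnetic potential is a first order perturbation, and most results in this case are Strichartz estimates, see e.g.\ \cite{DFVV,EGS,JZ}. Beceanu and Kwon \cite{BK} obtained $L^1\to L^\infty$ decay in dimension three for regular short range potentials. In the plane there is a further obstacle: if the total flux is not zero, then $A$ cannot decay faster than $|x|^{-1}$, in any gauge. For such fields, decay in weighted $L^2$ spaces is due to Kova\v{r}\'{\i}k \cite{Ko}.

Fanelli, Felli, Fontelos and Primo \cite{FFFP} proved \eqref{decay} for one Aharonov--Bohm solenoid, that is, when $B$ is a point mass and $V=0$. Their theorem was extended to homogeneous electromagnetic potentials in \cite{FFFP2}, and to wave and Klein--Gordon equations in \cite{FZZ,GYZZ}. These proofs separate variables, which is no longer possible in polar coordinates once a second solenoid is present. For several solenoids, Strichartz estimates were recently obtained by Yang and Zhang \cite{YZ}. We know of no published proof of \eqref{decay} for two solenoids, or for a class of fields defined by a scale invariant norm.

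Our goal is to prove \eqref{decay} under the sole assumption \eqref{hyp}. Separation of variables is replaced by an expansion in which the field is never differentiated and $A$ enters only through a phase. Given $x,y,z_1,\dots,z_n\in\R^2$, let $\gamma$ be the polygonal path with vertices $z_0=y,z_1,\dots,z_n,z_{n+1}=x$. Put $d_j=|z_{j+1}-z_j|$ and $|\gamma|=\sum d_j$, and let $\phi_j\in(-\pi,\pi]$ be the angle by which $\gamma$ turns at $z_j$, counted counterclockwise. We discard the null set on which some $d_j$ or $\phi_j$ vanishes. Consider the contour and the sector
\[
\Gamma=\big\{\sigma+2i\arctan\big(\tan\tfrac\pi8\tanh\tfrac\sigma2\big):\sigma\in\R\big\},\qquad
\Sigma=\big\{|\kappa|\geq\tfrac18,\ |\arg\kappa+\tfrac\pi4|\leq\tfrac\pi3\big\}.
\]
On $\Gamma$ one has $\sinh\frac s2\in e^{i\pi/8}\R$, so that $\cosh s-1\in e^{i\pi/4}[0,\infty)$. Hence
\begin{equation}\label{amp}
a_\gamma(\kappa)=\int_{\Gamma^{n+1}}\prod_{j=0}^ne^{-\kappa d_j(\cosh s_j-1)}
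\prod_{j=1}^n\cot\frac{\phi_j+i(s_j-s_{j-1})}2\,ds_0\cdots ds_n
\end{equation}
converges and is holomorphic in $\Sigma$. We write $\Lambda(d)=1+\log_+(1/d)$.

\begin{Theorem}[Representation formula]\label{thm:rep}
For every $M$ there is $\e(M)\in(0,1]$ with the following property. Let $V=0$ and $B\in C_c^\infty(\R^2)$, with $\|B\|_{L^1}\leq M$ and $\|B\|_{L^\infty}\leq\e(M)$. For $\kappa\in\Sigma$ with $\Re\kappa>0$,
\begin{equation}\label{rep}
(H+\kappa^2)^{-1}(x,y)=\frac1{4\pi}\sum_{n=0}^\infty\Big(\frac i{4\pi}\Big)^n
\int_{\R^{2n}}e^{-\kappa|\gamma|+i\int_\gamma A}\,a_\gamma(\kappa)\prod_{j=1}^nB(z_j)\,dz .
\end{equation}
Moreover,
\begin{equation}\label{repbound}
\sum_{n=0}^\infty\int_{\R^{2n}}\sup_{\Sigma}|a_\gamma|\prod_{j=1}^n|B(z_j)|\,dz
\leq C(M)\frac{\Lambda(|x-y|)}{\jb{x-y}^{1/2}} .
\end{equation}
\end{Theorem}

\begin{remark}
Formula \eqref{rep} is a continuous analogue of the series found by \v{S}\v{t}ov\'{\i}\v{c}ek \cite{St} for point solenoids, which suggested it. The total variation of $B$ need not be small. Any field of finite total variation meets the $L^\infty$ condition once it is averaged over a sufficiently large scale.
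\end{remark}

By comparing $H$ with the operator of the averaged field we obtain the following bound, in which $\widehat F(\tau)=\int e^{-ik\tau}F(k)\,dk$.

\begin{Theorem}[Kernel bound]\label{thm:kernel}
Assume \eqref{hyp}. Let $F$ be continuous and supported in $[\frac12,2]$, and let $\lambda>0$. For almost every $x,y$, with $d=\jb{\lambda(x-y)}$,
\begin{equation}\label{kernel}
\big|F(\lambda^{-1}\sqrt H)(x,y)\big|\leq C(M)\,\lambda^2\sup_{\tau\in\R}\frac{d^{1/2}|\widehat F(\tau)|}{d+|\tau|}.
\end{equation}
\end{Theorem}

This bound can be summed over all frequencies, and it gives our main result.

\begin{Theorem}[Time decay]\label{thm:main}
Assume \eqref{hyp}. Then
\[
\|e^{-itH}f\|_{L^p}\leq \frac{C(M)}{|t|^{1-2/p}}\|f\|_{L^{p'}},\qquad t\neq0,\quad p\in[2,\infty],\quad \frac1p+\frac1{p'}=1 .
\]
\end{Theorem}

\begin{remark}
The total variation cannot be replaced by an $L^q$ norm with $q>1$. Take a smooth field equal to $j4^{-j}$ on widely separated discs of radius $2^j$, $j\geq1$, and cut off on the doubled discs. It belongs to $L^q$ for every $q>1$. Suitable translates, dilates and gauge transforms of $H$ coincide on larger and larger discs with the Landau Hamiltonian, and so converge to it in the strong resolvent sense. Estimate \eqref{decay} would pass to the limit, which has a Gaussian eigenfunction. The same argument shows that $C(M)\to\infty$ as $M\to\infty$.

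Some sign condition on $V$ is needed to exclude bound states. Inverse square electric potentials are not integrable and are not covered. Our constant $C(M)$ is not explicit, since one step uses compactness.
\end{remark}

\subsection{Application 1: several Aharonov--Bohm solenoids}
Let $z_1,\dots,z_n$ be distinct points, let $\alpha_j\in\R$, and put
\[
A(x)=\sum_{j=1}^n\alpha_j\frac{(x-z_j)^\perp}{|x-z_j|^2},\qquad B=2\pi\sum_{j=1}^n\alpha_j\delta_{z_j},\qquad V=0 .
\]
Then $H$ is the Friedrichs extension from $C_c^\infty(\R^2\setminus\{z_1,\dots,z_n\})$. Multiplication by powers of $(x-z_j)/|x-z_j|\in\mathbb C$ changes the $\alpha_j$ by arbitrary integers. Theorem \ref{thm:main} therefore gives the following statement.

\begin{Corollary}[Time decay for several solenoids]
Estimate \eqref{decay} holds with a constant depending only on an upper bound for $\sum_j\dist(\alpha_j,\Z)$. In particular, the constant can be chosen to depend only on $n$.
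\end{Corollary}

Theorem \ref{thm:main} also allows infinitely many solenoids, even a dense set of them, if $\sum|\alpha_j|<\infty$.

\subsection{Application 2: wave and Klein--Gordon flows}

\begin{Corollary}\label{cor:wave}
Assume \eqref{hyp} and let $\zeta$ be smooth and supported in $[\frac12,2]$. For all $\lambda>0$ and $t\neq0$, with $C=C(M,\zeta)$,
\begin{align*}
\|e^{-it\sqrt H}\zeta(\lambda^{-1}\sqrt H)\|_{L^1\to L^\infty}&\leq C\lambda^2\jb{\lambda t}^{-1/2},\\
\|e^{-it\sqrt{1+H}}\zeta(\lambda^{-1}\sqrt H)\|_{L^1\to L^\infty}&\leq C\jb{\lambda}^2|t|^{-1}.
\end{align*}
The spectrum of $H$ is purely absolutely continuous, and the spectral density of $\sqrt H$ at almost every $k>0$ has a kernel bounded by $C(M)\,k\jb{k(x-y)}^{-1/2}$.
\end{Corollary}

The paper is arranged as follows. Section \ref{sec:setting} shows that averaging the field changes the resolvent at negative energy by a summable matrix. Section \ref{sec:rep} proves Theorem \ref{thm:rep}. Section \ref{sec:unique} contains a uniqueness theorem, which takes the place of any spectral assumption. Theorem \ref{thm:kernel} is proved in Section \ref{sec:kernel}, and its consequences in Section \ref{sec:final}. The reduction to smooth coefficients is in the Appendix.

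\section{Functional setting}\label{sec:setting}

Write $\nabla_A=\nabla-iA$. Since $\K\in L^{4/3}+L^\infty$, we have $A\in L^{4/3}_{\rm loc}$. We define $H$ as the operator of the form
\[
q(u)=\int|\nabla_Au|^2+V|u|^2,\qquad \mathcal D=\{u\in L^2\cap L^4:\ \nabla_Au,\ V^{1/2}u\in L^2\}.
\]
The elements of $\mathcal D$ belong to $W^{1,1}_{\rm loc}$ and satisfy the diamagnetic inequality $|\xi\cdot\nabla|u||\leq|\xi\cdot\nabla_Au|$, $\xi\in\R^2$. By Sobolev's inequality, $q$ is closed. Its domain is dense by Lemma \ref{l:approx}.

We call $(B,V)$ \emph{regular} if $B,V\in C_c^\infty$. Bounds for the kernel of a bounded continuous function of $H$ are preserved by strong resolvent limits. By Lemma \ref{l:approx}, it is therefore enough to prove Theorems \ref{thm:kernel} and \ref{thm:main} for regular pairs. For these we use two classical facts.
\begin{itemize}
\item[(F1)] If $A$ is smooth and $V\geq0$, the kernel of $e^{-tH}$ is dominated by the free heat kernel \cite{Si}. Hence $|(H+1)^{-1}(x,y)|\leq Y(x-y)$, where $Y$ is the fundamental solution of $1-\Delta$.
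\item[(F2)] The resolvent $G(k)=(H-k^2)^{-1}$, $\Im k>0$, extends continuously to $k>0$ as an operator from $\jb{x}^{-1}L^2$ to $\jb{x}L^2$ \cite{IS}. If $f\in L^2$ has compact support, then $u=G(k)f$ satisfies
\[
\lim_{R\to\infty}\frac1R\int_{R<|x|<2R}\Big|\frac x{|x|}\cdot\nabla_Au-iku\Big|^2=0 .
\]
\end{itemize}
The letters $P,Q$ denote unit squares, identified with their centres in $\Z^2$. The blocks of an operator $T$ are $T_{PQ}=1_PT1_Q$, measured in the operator norm of $L^2$. We write $D(z,r)$ for an open disc, and $cD$ for the concentric dilate of a disc $D$.

The singular part of $A$ is not uniformly square integrable. We compensate for this by a corrector, in the spirit of Cioranescu and Murat \cite{CM}.

\begin{Lemma}\label{l:comp}
Let $(B,V)$ be regular, $V\geq0$, and $m=\|B\|_{L^1}+\|V\|_{L^1}\leq M$. Put $\varphi_\pm=Y*B_\pm$. Let $A_0$ and $a$ be smooth real vector fields with $\|\curl A_0\|_{C^1}\leq1$ and
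\begin{equation}\label{abound}
|a|\leq|\nabla\varphi_+|+|\nabla\varphi_-|+C_0\,e^{-|\cdot|/2}*|B| .
\end{equation}
Put $A=A_0+a$, $\cR=(-\nabla_A^2+V+1)^{-1}$ and $\cR_0=(-\nabla_{A_0}^2+1)^{-1}$. Then, with $C=C(M,C_0)$,
\begin{equation}\label{comp}
\sum_{P,Q}e^{|P-Q|/4}\|(\cR-\cR_0)_{PQ}\|\leq Cm,\qquad
\|\nabla_A\cR-\nabla_{A_0}\cR_0\|\leq Cm^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $m_P=\int e^{-|z-P|/2}(|B|+V)\,dz$, so that $\sum m_P\lesssim m$. Minkowski's inequality gives $\|\varphi_\pm\|_{L^4(3P)}+\|\nabla\varphi_\pm\|_{L^{4/3}(P)}\lesssim m_P$. Since $\Delta\varphi_\pm\leq\varphi_\pm$,
\[
4|\nabla\varphi_\pm|^2e^{-2\varphi_\pm}\leq\Delta(e^{-2\varphi_\pm}-1)+2\varphi_\pm .
\]
Integrate this against a cutoff. For $\omega=e^{-\varphi_+-\varphi_-}$ and $b=\nabla\omega-ia\omega$ we obtain
\begin{equation}\label{corr}
\|1-\omega\|_{L^4(P)}+\|b\|_{L^{4/3}(P)}+\|b\|^2_{L^2(P)}+\|V\|_{L^1(P)}\lesssim m_P .
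\end{equation}
For $f\in L^2$ put $w_f=\cR_0f$ and
\[
[f]_P=\|w_f\|_{L^\infty(P)}+\|\nabla_{A_0}w_f\|_{L^4(P)}+\|f\|_{L^2(P)} .
\]
On $3P$ we can choose a gauge in which $A_0$ is bounded in $C^1$. By (F1) and interior $H^2$ estimates,
\begin{equation}\label{wP}
[f]_P\lesssim\sum_Qe^{-|P-Q|/2}\|f\|_{L^2(Q)} .
\end{equation}
Let $q_1$ be the sesquilinear form of $-\nabla_A^2+V+1$, and let $e_f=\omega w_f-\cR f$. We have $\nabla_A(\omega w_f)=\omega\nabla_{A_0}w_f+bw_f$, and an integration by parts gives
\begin{equation}\label{resid}
q_1(e_f,h)=\jb{bw_f,\nabla_Ah}-\jb{b\cdot\nabla_{A_0}w_f,h}-\jb{(1-\omega)f,h}+\jb{V\omega w_f,h}.
\end{equation}
Put $h_P^2=\int_P|\nabla_Ah|^2+(V+1)|h|^2$. The diamagnetic inequality gives $\|h\|_{L^4(P)}\lesssim h_P$. So \eqref{corr} and \eqref{resid} imply
\begin{equation}\label{resid2}
|q_1(e_f,h)|\lesssim\sum_Pm_P^{1/2}[f]_Ph_P,\qquad
|q_1(e_f,\omega w_g)|\lesssim\sum_Pm_P[f]_P[g]_P .
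\end{equation}
The choice $h=e_f$ gives $q_1(e_f,e_f)\lesssim m\|f\|^2$. With \eqref{corr}, this proves the second bound in \eqref{comp}. The choice $h=e^{-|x-P|}e_f$ gives the Agmon estimate
\[
(e_f)_P\lesssim\sum_{P'}e^{-|P-P'|/2}m_{P'}^{1/2}[f]_{P'} .
\]
Finally, $\cR g=\omega w_g-e_g$, so that
\[
\jb{(\cR_0-\cR)f,g}=\jb{(1-\omega)w_f,g}+q_1(e_f,\omega w_g)-q_1(e_f,e_g).
\]
Combining these estimates, we find
\begin{equation}\label{Tblocks}
\|(\cR-\cR_0)_{Q'Q}\|\lesssim\sum_{P,P'}(m_Pm_{P'})^{1/2}e^{-(|Q-P|+|P-P'|+|P'-Q'|)/2}.
\end{equation}
Summation gives the first bound in \eqref{comp}.
\end{proof}

The next lemma says that the force exerted on a wave is at most linear in the local mass of $|B|+V$, however concentrated that mass may be. For a real vector field $X$ put
\[
\Pi_u=\Re\big(\nabla_Au\otimes\overline{\nabla_Au}\big),\qquad
\cS_u(X)=\int2\,\Pi_u:\nabla X-\big(|\nabla_Au|^2-|u|^2\big)\dive X .
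\]

\begin{Lemma}\label{l:force}
Let $(B,V)$ be regular with $V\ge0$, let $D$ be a disc of radius $\ell\leq1$, and let $(H-1)u=f$ in $4D$. Let $X\in C^2_c(D)$ satisfy $|\partial^\alpha X|\leq\ell^{-|\alpha|}$ for $|\alpha|\leq2$. Put $m=\int_{4D}(|B|+V)$ and $U=\|u\|+\ell^2\|f\|$, with norms in $L^2(4D)$. Then, with an absolute constant,
\[
|\cS_u(X)|+\ell^{-1}\int_DV|u|^2\lesssim\ell^{-3}\big(mU+\ell^2\|f\|\big)U .
\]
\end{Lemma}

\begin{proof}
Rescale $D$ to the unit disc. The equation becomes $(H-\ell^2)u=f$, the term $|u|^2$ in $\cS_u$ becomes $\ell^2|u|^2$, and the required bound is $(mU+\|f\|)U$ with $U=\|u\|+\|f\|$.

Take $\eta\in C_c^\infty(3D)$ equal to $1$ on $D$, and put $F=(H+1)(\eta u)$. Caccioppoli's inequality and (F1) give
\[
\|\nabla_Au\|_{L^2(3D)}+\|F\|_{L^2}+\|\eta u\|_{L^\infty}\lesssim U .
\]
This bounds the term containing $V$, and it proves the lemma if $m\geq1$.

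Let $m\leq1$, and let $\chi\in C_c^\infty(4D;[0,1])$ equal $1$ on $3D$. After a gauge transformation, $A$ coincides on $3D$ with $a=\chi\,\K*(\chi B)$. Since $\K+\nabla^\perp Y$ is bounded, Lemma \ref{l:comp} applies to $(\chi B,\chi V)$ with $A_0=0$. Thus $w=(1-\Delta)^{-1}F$ satisfies
\[
\|w\|_{H^2}\lesssim U,\qquad\|u-w\|_{L^2(D)}\lesssim mU,\qquad\|\nabla_Au-\nabla w\|_{L^2(D)}\lesssim m^{1/2}U .
\]
In $D$ we have $(-\Delta-\ell^2)w=h$, where $h=f+(1+\ell^2)(u-w)$. The expression $\cS_w(X)$, formed with $A=0$, equals $2\Re\int h\,X\cdot\nabla\bar w$ and so obeys the required bound.

Now expand $\cS_u(X)-\cS_w(X)$. The terms containing $u-w$, and those quadratic in $\nabla_Au-\nabla w$, are $O(mU^2)$. The remaining ones are real parts of
\[
\int\Psi\cdot(\nabla_Au-\nabla w)=-\int(u-w)\dive\Psi-i\int(\Psi\cdot a)u,
\]
with $\Psi\in H^1_0(D)$ and $\|\Psi\|_{H^1}\lesssim U$. They are also $O(mU^2)$, since $\|a\|_{L^{4/3}}\lesssim m$.
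\end{proof}

\section{Proof of Theorem \ref{thm:rep}}\label{sec:rep}

We first derive the formula for large $\kappa$ from a transport equation with complex angles.

\begin{Lemma}\label{l:identity}
Let $B\in C_c^\infty$ and $V=0$. Then \eqref{rep} holds for all sufficiently large real $\kappa$.
\end{Lemma}

\begin{proof}
Let $\zeta=\theta+is$ vary in the cylinder $\mathbb C/2\pi\Z$, and put $\bar\partial=\partial_\theta+i\partial_s$. A fundamental solution of $\bar\partial$ is $\frac1{4\pi}\cot\frac\zeta2$. We denote convolution with it by $\bar\partial^{-1}$. Put $e=(\cos\theta,\sin\theta)$ and
\[
\cL=e\cdot\nabla_A+\kappa\cosh s,\qquad\cM=e^\perp\cdot\nabla_A+i\kappa\sinh s,\qquad
p=e\cosh s+ie^\perp\sinh s .
\]
Direct computation gives
\begin{equation}\label{algebra}
[\bar\partial,\cL]=\cM,\quad[\cL,\cM]=-iB,\quad\nabla_A+\kappa p=e\cL+e^\perp\cM,\quad\bar\partial p=0,\quad p\cdot p=1 .
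\end{equation}
For fixed $\zeta$ the operator $\cL$ is injective on bounded functions, and for $j=1,2$
\begin{equation}\label{Linv}
\cL^{-j}h(x,\zeta)=\int_0^\infty r^{j-1}e^{-\kappa r\cosh s+i\int_{[x-re,x]}A}\,h(x-re,\zeta)\,dr .
\end{equation}
For $\kappa\geq1$, the operator $(\cosh s)^j\cL^{-j}$ has norm $O(\kappa^{-j})$ on the space $C^2_b$ of functions of $(x,\zeta)$. The operator $\bar\partial^{-1}(\cosh s)^{-2}$ is bounded on the same space. Hence, for $f\in C_c^\infty(\R^2)$ and $\kappa$ large, the equation
\begin{equation}\label{fixed}
h=\frac f{4\pi}+iB\,\bar\partial^{-1}\cL^{-2}h
\end{equation}
is solved in $C^2_b$ by its Neumann series. Put $g=\cL^{-1}h$, $F=\cL^{-2}h$ and $u=\iint F\,d\theta\,ds$. By \eqref{algebra} and \eqref{fixed},
\[
\cL(\cM F+\bar\partial g)=(\cM g-iBF)+(\bar\partial h-\cM g)=0 .
\]
So $\cM F=-\bar\partial g$, and therefore
\begin{equation}\label{key}
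(\nabla_A+\kappa p)F=eg-e^\perp\bar\partial g=-\bar\partial(e^\perp g).
\end{equation}
Integration over the cylinder gives $\nabla_Au=-\kappa\iint pF$. Next take the scalar product of \eqref{key} with $p$ and integrate:
\[
\nabla_A\cdot\iint pF+\kappa u=\int_0^{2\pi}\big[g\sinh s\big]_{s=-\infty}^{s=+\infty}\,d\theta .
\]
As $s\to\pm\infty$ we have $\kappa g\cosh s-h\to0$ and $h\to(f\pm Bu)/4\pi$. The right hand side is thus $f/\kappa$, and $(H+\kappa^2)u=f$. Since $h$ has compact support in $x$, the function $u$ decays exponentially. So $u=(H+\kappa^2)^{-1}f$.

Insert the Neumann series in the definition of $u$, and use $r\,dr\,d\theta=dz$ in \eqref{Linv}. All integrals converge absolutely, and we obtain \eqref{rep} with $\R$ in place of $\Gamma$ in \eqref{amp}. Finally, deform all $n+1$ contours simultaneously through the graphs $\{\Re s+it\Im s:s\in\Gamma\}$, $0\leq t\leq1$. A pole of a cotangent requires $\Re s_j=\Re s_{j-1}$, hence $s_j=s_{j-1}$ and $\phi_j=0$. So no pole is crossed.
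\end{proof}

The amplitude remains bounded when the path is almost straight, and it is small when the path turns between two long sides.

\begin{Lemma}\label{l:amp}
Let $g_j=\min\{1,|\phi_j|^{-1}\min(d_{j-1},d_j)^{-1/2}\}$. With an absolute constant $C$,
\[
\sup_\Sigma|a_\gamma|\leq C^{n+1}\jb{\max_jd_j}^{-1/2}\prod_{j=0}^n\Lambda(d_j)\prod_{j=1}^ng_j .
\]
\end{Lemma}

\begin{proof}
For functions on $\Gamma$ and $a>0$ put $\|F\|_{(a)}=a^{-1/2}\|F\|_{L^2}+a^{1/2}\|F'\|_{L^2}$. Define
\[
\tn F=\inf\Big\{\|F_0\|_{W^{1,\infty}}+\sum_{i\geq1}\|F_i\|_{(a_i)}\Big\},
\]
the infimum being over all finite decompositions $F=\sum_{i\geq0}F_i$ and all $a_i>0$. Then $\|F\|_{L^\infty}\leq\tn F$.

Let $E_d(s)=e^{-\kappa d(\cosh s-1)}$ and $b=\min\{1,|\kappa d|^{-1/2}\}$. On $\Gamma$ we have $|E_d|\leq\exp(-c|\kappa|d(\cosh\Re s-1))$. Hence
\[
|E_d|\leq1,\quad|E_d'|\lesssim b^{-1},\quad\|E_d\|_{L^1}\lesssim b\Lambda(d),\quad\|E_d\|_{(b)}\lesssim\Lambda(d).
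\]
The product rule gives
\begin{equation}\label{product}
\|E_dF\|_{(\min(a,b))}\lesssim\Lambda(d)\|F\|_{(a)},\qquad\|E_dF\|_{(b)}\lesssim\Lambda(d)\|F\|_{W^{1,\infty}} .
\end{equation}
Let $K_\phi$ be the operator on $\Gamma$ with kernel $\cot\frac{\phi+i(s-s')}2$. We claim that
\begin{equation}\label{step}
\tn{K_\phi(E_dF)}\lesssim\Lambda(d)\min\{1,b/|\phi|\}\,\tn F .
\end{equation}
The function $\cot\frac\zeta2-\frac2\zeta$ and its derivative are bounded for $|\Re\zeta|\leq\frac32\pi$. This part of the kernel maps $L^1$ to $W^{1,\infty}$, and contributes $O(b\Lambda(d)\tn F)$.

The remaining part is a multiple of the Cauchy integral on the Lipschitz graph $\Gamma$, evaluated on $\Gamma-i\phi$. It commutes with $d/ds$, and it is bounded on $L^2$ uniformly in $\phi$ by \cite{CMM}. So it is bounded in every norm $\|\cdot\|_{(a)}$, and by \eqref{product} it contributes $O(\Lambda(d)\tn F)$. Also $|s-s'-i\phi|\gtrsim|s-s'|+|\phi|$, so its kernel has $\|\cdot\|_{(|\phi|)}$ norm $O(1/|\phi|)$ as a function of $s$. This gives the second bound $O(|\phi|^{-1}\|E_dF\|_{L^1})$ and proves \eqref{step}.

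Let $d_l$ be the longest side. In \eqref{amp}, integrate successively in $s_0,\dots,s_{l-1}$ and in $s_n,\dots,s_{l+1}$. Starting from $F=1$ at both ends, apply \eqref{step} at every vertex; the transpose of $K_\phi$ is $-K_{-\phi}$. What remains is the integral of $E_{d_l}$ against two bounded functions, and $\|E_{d_l}\|_{L^1}\lesssim\jb{d_l}^{-1/2}\Lambda(d_l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
Write $dB^n=\prod_{j\le n}|B(z_j)|\,dz$. Since $\|B\|_{L^\infty}\leq1$, successive integration gives, for $n\geq1$,
\begin{equation}\label{logs}
\int\prod_{j=0}^n\Lambda(d_j)^2\,dB^n\leq\big(C(1+M)\big)^n .
\end{equation}
Consider next $N\geq3$ consecutive vertices $z_1,\dots,z_N$, and let $\rho\geq N^4$. We claim that
\begin{equation}\label{block}
\int\prod_{j=2}^{N-1}g_j\,dB^N\leq N\pi\rho^2\|B\|_{L^\infty}M^{N-1}+\rho^{-1/4}M^N+\frac{M^N}{(N-1)!}.
\end{equation}
The first term accounts for configurations with a side of length at most $\rho$. The second accounts for the other configurations with some $|\phi_j|>\rho^{-1/4}$. In those which remain, any two sides make an angle smaller than $\pi/2$. Then $|z_j-z_1|$ increases with $j$, and symmetry in $z_2,\dots,z_N$ gives the third term.

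Given $\beta>0$, choose $N$, then $\rho$, then $\e(M)$, so that the right hand side of \eqref{block} is at most $\beta^N$. Grouping the vertices in blocks of $N$, we get $\int\prod g_j\,dB^n\leq C(M,\beta)\beta^n$.

We have $\max d_j\geq|x-y|/(n+1)$. By Lemma \ref{l:amp}, \eqref{logs} and the Cauchy--Schwarz inequality, the $n$-th term in \eqref{repbound}, $n\geq1$, is at most
\[
C(M,\beta)\big(C(1+M)\beta\big)^{n/2}\jb{x-y}^{-1/2}.
\]
Taking $\beta$ small proves \eqref{repbound}. Formula \eqref{rep} now follows from Lemma \ref{l:identity} by analytic continuation.
\end{proof}

\section{A uniqueness theorem}\label{sec:unique}

We shall take limits of solutions to $(H-1)u=0$ along sequences of fields, and retain only gauge invariant quantities. Let $0\leq w\in H^1_{\rm loc}$. Let $\Pi$ be a locally finite measure with values in the symmetric matrices, $\sigma\geq0$ a locally finite measure, and $\mu\geq0$ a \emph{finite} measure. Put
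\[
\cS(X)=\int2\,\nabla X:d\Pi-\frac12\int w^2\Delta\dive X\,dx .
\]
We call $(w,\Pi,\sigma,\mu)$ \emph{admissible} in an open set $\Omega$ if, in $\Omega$,
\begin{gather}
\Pi\geq\nabla w\otimes\nabla w\,dx,\qquad\tfrac12\Delta(w^2)=\tr\Pi+\sigma-w^2,\label{adm1}\\
|\cS(X)|+\ell^{-1}\sigma(D)\leq C\ell^{-3}\mu(5D)\int_{5D}w^2 .\label{adm2}
\end{gather}
Here $D$ is any disc of radius $\ell\leq1$ with $5D\subset\Omega$, the field $X\in C^3_c(D)$ is as in Lemma \ref{l:force}, and $C$ is a fixed absolute constant. By that lemma, $(|u|,\Pi_u,V|u|^2,|B|+V)$ is admissible wherever $(H-1)u=0$. Put
\[
w_*(z)=\int_{D(z,10)}w^2,\qquad E(R)=\frac1R\int_{R<|x|<2R}w^2,\qquad E^*(R)=\sup_{R'\geq R}E(R').
\]

\begin{Proposition}\label{p:unique}
If $(w,\Pi,\sigma,\mu)$ is admissible in $\R^2$ and $E(R)\to0$ as $R\to\infty$, then $w=0$.
\end{Proposition}

In this section implicit constants are absolute. By \eqref{adm1}, the mass of $\tr\Pi$ on a set is controlled by the integral of $w^2$ on its unit neighbourhood. By \eqref{adm2} and a partition of unity, if $\|X\|_{C^2}\lesssim1$ and $X$ is supported in a compact set $S$, then
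\begin{equation}\label{unitforce}
|\cS(X)|+\sigma(S)\lesssim\int_{\dist(z,S)<6}w_*\,d\mu .
\end{equation}
We begin with two Morawetz estimates.

\begin{Lemma}\label{l:mor}
There are absolute constants $\e_0,L_0>0$ such that, for $L,R\geq L_0$:
\begin{itemize}
\item[i)] if the quadruple is admissible in $D(z,L)$ and $\mu(D(z,L))\leq\e_0$, then
\[
w_*(z)\lesssim L^{-1}\int_{D(z,L)}w^2;
\]
\item[ii)] if it is admissible in $\{|x|>R/10\}$, then
\[
E(R)\lesssim\limsup_{R'\to\infty}E(R')+\int_{|z|>R/5}w_*\,d\mu+R^{-2}E^*(R/4).
\]
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{adm1}, for every test function $g$,
\begin{equation}\label{lagr}
\int g\,d\tr\Pi=\int\big(g+\tfrac12\Delta g\big)w^2-\int g\,d\sigma .
\end{equation}

i) Put $\psi=(a^2+|x-z|^2)^{1/2}$ and $g=a^2\psi^{-3}$, with $a$ a large absolute constant. Then $\nabla^2\psi\geq gI$ and $|\Delta g|+|\Delta^2\psi|\lesssim a^{-2}g$. Let $\chi$ be a cutoff at scale $L$, equal to $1$ on $D(z,L/8)$ and supported in $D(z,L/4)$. Apply \eqref{unitforce} to $X=\chi\nabla\psi$, and \eqref{lagr} to $\chi g$. The terms with $\Delta g$ and $\Delta^2\psi$ are absorbed, and we obtain
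\begin{equation}\label{local}
w_*(z)\lesssim\int\chi gw^2\lesssim L^{-1}\int_{D(z,L/2)}w^2+\e_0\sup_{D(z,L/3)}w_* .
\end{equation}
Put $d(z')=L-|z'-z|$, and let $S$ be the supremum of $d(z')w_*(z')$ over $d(z')\geq10$. When $d(z')\geq L_0$ we use \eqref{local} in $D(z',d(z'))$. When $d(z')\leq L_0$ we use $w_*(z')\leq\int_{D(z,L)}w^2$. Thus $S\lesssim\int_{D(z,L)}w^2+\e_0S$, which proves i).

ii) Let $\psi$ be radial with $\psi'(r)=\theta(r/R)$. Here $\theta$ is smooth, vanishes on $[0,\frac14]$, equals $1$ on $[8,\infty)$, and has positive derivative in between. Then $\psi$ is convex, $|\Delta^2\psi|\lesssim|x|^{-3}$, and $\nabla^2\psi\gtrsim R^{-1}I$ for $R/2\leq|x|\leq4R$. Apply \eqref{unitforce} to $\nabla\psi$, cut off at $|x|\approx R'$, and apply \eqref{lagr} to $R^{-1}$ times a cutoff to this annulus. The outer cutoff costs $O(E^*(R'/2))$. Let $R'\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unique}]
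We use Carleman weights whose convexity is placed where $\mu$ has mass, an idea taken from Koch and Tataru \cite{KoT}. The weight becomes flat beyond a finite radius, as in Datchev \cite{Da}. We select that radius by the maximal theorem.

\smallskip\noindent\emph{Step 1: $w\in L^2$.}
For large $|z|$, Lemma \ref{l:mor} i) gives $w_*(z)\lesssim E^*(|z|/2)$. Then ii) gives $E^*(R)\leq o(1)E^*(R/10)$ as $R\to\infty$. So $E^*$ decays faster than any power. Hence $w\in L^2$ and $\tr\Pi$ is finite.

\smallskip\noindent\emph{Step 2: a weighted inequality.}
Put $r=|x|$ and $s=\log r+\mathrm{const}$. Let $Z(s)$ satisfy $Z'=e^{\Phi}$ with $\Phi\in C^2$, and let $\chi(s)\geq0$ be a cutoff with bounded derivatives. For $\tilde Z=\chi Z$, identity \eqref{lagr} gives
\[
\cS(\tilde Zx)+2\int\tilde Z\,d\sigma=\int2\tilde Z'\,\frac{x\otimes x}{r^2}:d\Pi
+\int\big(2r^2\tilde Z-\tfrac12\tilde Z'''\big)w^2\frac{dx}{r^2}.
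\]
We use the first condition in \eqref{adm1} and the inequality $2w_s^2\geq-\Phi'(w^2)_s-\frac12\Phi'^2w^2$. Since $dx/r^2=ds\,d\theta$, an integration by parts yields
\begin{equation}\label{carl}
\int\chi\big(2r^2Z+\tfrac12e^\Phi\Phi''\big)w^2\frac{dx}{r^2}\leq\cS(\tilde Zx)+2\int\tilde Z\,d\sigma+\mathrm{Err},
\end{equation}
where
\[
|\mathrm{Err}|\lesssim\int_{\supp\chi'}\big(|Z|+|Z'|+|Z''|\big)\big(d\tr\Pi+r^{-2}w^2dx\big).
\]
Let $N$ be large, and suppose that $|Z'|\lesssim N|Z|$ and $|Z''|\lesssim N^2|Z|$. We estimate the first two terms on the right of \eqref{carl} by \eqref{adm2}, using a partition of unity on discs $D$ of radius $\min\{1,r/2N\}$ whose dilates $5D$ have bounded overlap.

Consider a subfamily of these discs, contained in $\{r\leq2N\}$. Let $\mu'$ be the restriction of $\mu$ to a set containing their dilates. Fix a smooth $\eta$ with $1_{[-10,10]}\leq\eta\leq1_{[-11,11]}$ and put
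\[
\beta(s)=N\int\eta\big(N(s-s(z))\big)\,d\mu'(z).
\]
Then $N\mu(5D)\leq\beta(s(x))$ for $x\in5D$. So the contribution of the subfamily is at most
\begin{equation}\label{logforce}
CN^2\int_{\bigcup5D}\beta\,|Z|\,w^2\frac{dx}{r^2}.
\end{equation}

\smallskip\noindent\emph{Step 3: $w$ has compact support.}
We shall choose absolute constants in this order: $c$ small, $K$ large, and $\e\leq\e_0$ with $K\e$ small. Take $r_0\geq1$ with $\mu(|z|>r_0/2)\leq\e$. By the Hardy--Littlewood maximal inequality on the line, there are arbitrarily large $N$ such that
\begin{equation}\label{good}
\mu\big\{|z|>r_0/2:\ |\log(|z|/N)|\leq t\big\}\lesssim\e\min(t,1)\qquad\text{for all }t>0 .
\end{equation}
For such $N$ put
\[
s=\log(r/N),\qquad\tau=cN,\qquad\delta=\tau^{-2/3},\qquad v(s)=\tau\big(\delta+\min(|s|,1)\big)^{1/2}.
\]
Let $\mu'$ be the restriction of $\mu$ to $r_0/2<|z|<Ne^{\delta/2}$. Since $N\delta\to\infty$, the function $\beta$ vanishes for $s\geq\delta$. Define $\Phi=\Phi_1-\Phi_0$ and $Z=\int_{-\infty}^se^\Phi$, where
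\begin{align*}
\Phi_0''&=\tau^2e^{-2|s|}/v,&&\Phi_0(0)=\Phi_0'(0)=0,\\
\Phi_1''&=K\tau^2\beta/v,&&\Phi_1=0\ \text{ for }s\geq\delta .
\end{align*}
By \eqref{good}, $\int_s^\infty\beta\lesssim\e(\delta+\min(|s|,1))$. A dyadic summation gives $|\Phi_1'|\lesssim K\e v$. Therefore $\Phi'\approx v$ for $s\leq-\delta$, and $-\Phi'\approx v$ for $s\geq\delta$. For $|s|\leq\delta$ we have $|\Phi'|\lesssim v\approx1/\delta$ and $|\Phi|\lesssim1$. It follows that
\[
Z\approx e^\Phi/v\quad(s\leq\delta),\qquad Z\approx\delta\gtrsim e^\Phi/v\quad(s\geq0),
\]
with constants independent of $c$ and $K$. In particular $Z$ satisfies the conditions of Step 2. Moreover $e^\Phi\Phi_0''\lesssim c^2r^2Z$. For small $c$, then,
\begin{equation}\label{positive}
2r^2Z+\tfrac12e^\Phi\Phi''\geq r^2Z+c_1Kc^2N^2\beta Z,
\end{equation}
with an absolute $c_1>0$.

Let $\chi$ vanish for $r\leq r_0$ and equal $1$ for $r\geq2r_0$. A further cutoff at infinity can be removed by Step 1. Consider first the discs centred in $\{s\leq\delta/4\}$. For large $K$, the part of \eqref{logforce} in $\{r\geq2r_0\}$ is absorbed by the last term of \eqref{positive}.

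The other discs have radius comparable to $1$. They contribute at most
\[
C\delta\int_{|z|>Ne^{\delta/5}}|z|\,w_*(z)\,d\mu(z).
\]
Apply Lemma \ref{l:mor} i) with $L=(|z|-N)/2\gtrsim N\delta$. If $x\in D(z,L)$ and $t=|x|-N$, then $2t/3\leq|z|-N\leq2t$. By Fubini's theorem and \eqref{good}, the contribution is at most
\[
C\delta\int_{|x|>N}w^2\,\frac{N+t}t\,\e\min\Big(\frac tN,1\Big)dx\lesssim\e\int_{|x|>N}Zw^2 .
\]
This is absorbed by the first term of \eqref{positive}.

Only terms supported in $\{r_0/2\leq r\leq4r_0\}$ are left. Regarding $Z$ as a function of $r$, we conclude that
\[
Z(8r_0)\int_{|x|>8r_0}w^2\leq C'N^3Z(4r_0),
\]
with $C'$ independent of $N$. Since $\Phi'\approx\tau$ in this range, $Z(8r_0)/Z(4r_0)$ grows exponentially in $N$. Hence $w=0$ for $|x|>8r_0$.

\smallskip\noindent\emph{Step 4: unique continuation.}
Suppose that $w=0$ near a point, which we take as the origin. By \eqref{adm1}, $\Pi$ and $\sigma$ vanish there too. Suppose also that $\mu(D(0,r_1))\leq\e$ for some $r_1\leq1$. We claim that $w=0$ in $D(0,r_1/16)$.

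Let $s=\log r$, and let $\mu'$ be the restriction of $\mu$ to $0<|z|<r_1$. Put
\[
\Phi'(s)=-N\Big(3-K\int_{-\infty}^s\beta-\min(e^{2s},1)\Big),\qquad Z=-\int_s^\infty e^\Phi .
\]
If $K\e$ is small, then $-3N\leq\Phi'\leq-N$ and $|Z|\approx e^\Phi/N$. For large $N$ and $r<1$,
\[
2r^2Z+\tfrac12e^\Phi\Phi''\gtrsim N^2(K\beta+r^2)|Z| .
\]
Let $\chi$ equal $1$ for $r\leq r_1/4$ and vanish for $r\geq r_1/2$. A further cutoff near the origin produces no error. For large $K$ we absorb \eqref{logforce} in $\{r\leq r_1/4\}$, and obtain
\[
|Z(r_1/16)|\int_{|x|<r_1/16}w^2\leq C'N^3|Z(r_1/8)| .
\]
The claim follows as $N\to\infty$.

Let $\Omega$ be the plane without the finitely many points where $\mu(\{z\})\geq\e$. By the claim, the set of points near which $w$ vanishes is open and closed in the connected set $\Omega$. It is not empty by Step 3. Thus $w=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:kernel}}\label{sec:kernel}

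Let $(B,V)$ be regular and satisfy \eqref{hyp}. From now on implicit constants depend only on $M$. Let $\eta_\rho\geq0$ be a radial mollifier supported in $D(0,\rho)$. Choose $\rho=\rho(M)$ so large that $B_0=\eta_\rho*B$ satisfies $\|B_0\|_{C^1}\leq\e(M)$. We denote by $A_0$, $H_0$, $G_0(k)$ and $\cR_0=(H_0+1)^{-1}$ the objects attached to the pair $(B_0,0)$.

By the mean value property, $\K-\eta_\rho*\K$ vanishes outside $D(0,\rho)$. So $a=A-A_0$ satisfies \eqref{abound}, and the self-adjoint operator $T=(H+1)^{-1}-\cR_0$ obeys
\begin{equation}\label{T}
\sum_{P,Q}e^{|P-Q|/4}\|T_{PQ}\|\lesssim1 .
\end{equation}
Put $z=1+k^2$ and
\[
\cG(k)=z+z^2G(k)=\big(z^{-1}-(H+1)^{-1}\big)^{-1},
\]
and define $\cG_0$ likewise. The resolvent identity reads
\begin{equation}\label{resid3}
\cG-\cG_0=\cG_0T\cG=\cG T\cG_0 .
\end{equation}
For a regular pair, the blocks of $T$ decay exponentially in $|P|+|Q|$ by \eqref{Tblocks}. Hence (F2) extends \eqref{resid3} to $k>0$.

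As in \cite{BG}, we work in a Wiener algebra. For a compact interval $I$, let $W(I)$ consist of the restrictions to $I$ of Fourier transforms of operator valued $L^1$ functions, with the quotient norm. This norm is submultiplicative, is unchanged by multiplication by $e^{ikL}$, $L\in\R$, and is controlled by the $C^2$ norm. We put $J=[\frac14,4]$ and $W=W(J)$.

\begin{Lemma}\label{l:G0}
The operators $G_0$ and $\cG_0$ both satisfy
\begin{equation}\label{G0}
\|(G_0)_{PQ}\|_W\lesssim\jb{P-Q}^{-1/2},\qquad\|\partial_k(G_0)_{PQ}\|_W\lesssim\jb{P-Q}^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\kappa\to-ik$ in \eqref{rep}. By Cauchy's estimates, the $C^2$ norm of $k\mapsto a_\gamma(-ik)$ on $[\frac15,5]$ is $O(\sup_\Sigma|a_\gamma|)$. Thus \eqref{repbound} gives the first bound, with the blocks regarded as maps from $L^\infty(Q)$ to $L^1(P)$. We pass to $L^2$ by (F1) and the identity
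\[
G_0=\cR_0+z\cR_0^2+z^2\cR_0G_0\cR_0 .
\]
By \eqref{wP}, this identity gives the same bound for $\nabla_{A_0}G_0$ and $G_0\nabla_{A_0}$.

For the derivative, put $L=(x-Q)\cdot\nabla_{A_0}$ and $F=-B_0(x)(x-Q)^\perp$. Then
\[
[H_0,L]=2H_0+i(\nabla_{A_0}\cdot F+F\cdot\nabla_{A_0}).
\]
Multiplying by $G_0$ on both sides, we get
\[
k\partial_kG_0=LG_0-G_0L-2G_0-iG_0(\nabla_{A_0}\cdot F+F\cdot\nabla_{A_0})G_0 .
\]
This holds for the blocks when $\Im k>0$, and by continuity when $k>0$. Hence
\[
\|\partial_k(G_0)_{PQ}\|_W\lesssim\jb{P-Q}^{1/2}+\sum_{P'}\|B_0\|_{L^\infty(P')}\frac{\jb{P'-Q}^{1/2}}{\jb{P-P'}^{1/2}}.
\]
The last quotient is $O(\jb{P-Q}^{1/2})$, and $\sum\|B_0\|_{L^\infty(P')}\lesssim1$.
\end{proof}

\begin{Lemma}\label{l:lap}
We have $\|G(k)_{PQ}\|\lesssim1$ for all $k\in J$ and all $P,Q$.
\end{Lemma}

\begin{proof}
By scaling we may take $k=1$. For each regular pair the supremum over $P,Q$ is finite, by \eqref{resid3} and Lemma \ref{l:G0}. Suppose that there is no uniform bound. Then there are regular pairs $(B_n,V_n)$ satisfying \eqref{hyp}, and functions $f_n$, each supported in one square, such that $\|f_n\|_{L^2}\to0$ and the corresponding $u_n=G(1)f_n$ satisfy $\sup_P\|u_n\|_{L^2(P)}=1$. After a translation, the norm on the central square is at least $\frac12$.

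By Caccioppoli's inequality and the diamagnetic inequality, we may pass to a subsequence along which $|u_n|\to w\neq0$ in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$, and
\[
\Pi_{u_n}\rightharpoonup\Pi,\qquad V_n|u_n|^2\rightharpoonup\sigma,\qquad|B_n|+V_n\rightharpoonup\mu
\]
vaguely. The limit is admissible in $\R^2$. Indeed, the inequality in \eqref{adm1} follows by lower semicontinuity, the identity follows from the equation, and \eqref{adm2} follows from Lemma \ref{l:force}. We shall show that $E(R)\to0$, which contradicts Proposition \ref{p:unique}.

We may also assume that the norms of the blocks of $T=T_n$ converge to numbers $t_{PQ}$. These are summable. Let $\chi$ be the indicator function of the union of the squares with $|P|\leq L$, and put
\[
\delta_L=\sum_{\max(|P|,|Q|)>L}t_{PQ}.
\]
Then $\delta_L\to0$ as $L\to\infty$. We now omit the index $n$. Let $v=\cG f=2f+4u$. By \eqref{resid3},
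\[
v=\cG_0g+\cG_0h,\qquad g=\chi T\chi v,\qquad h=f+(T-\chi T\chi)v .
\]
For a fixed square $P'$, estimates \eqref{T} and \eqref{G0} give
\[
\limsup_n\|\cG_0h\|_{L^2(P')}\lesssim\sum_{\max(|P|,|Q|)>L}\jb{P'-P}^{-1/2}t_{PQ}.
\]
Here we may pass to the limit in the sum because $\jb{P'-P}^{-1/2}e^{-|P-Q|/4}$ tends to zero as $(P,Q)\to\infty$. By Minkowski's inequality, for every $R\geq1$,
\begin{equation}\label{rest}
\limsup_n\|\cG_0h\|_{L^2(P')}\lesssim\delta_L,\qquad
\limsup_n\frac1R\int_{R<|x|<2R}|\cG_0h|^2\lesssim\delta_L^2 .
\end{equation}
Put $U=G_0g$. The number $\jb{v,g}$ is real, and $\sum_P\|g\|_{L^2(P)}\lesssim1$. Hence
\[
4\Im\jb{U,g}=-\Im\jb{\cG_0h,g},\qquad\limsup_n|\Im\jb{U,g}|\lesssim\delta_L .
\]
By Green's formula, $\Im\jb{U,g}$ is the flux $\Im\int\bar U\frac x{|x|}\cdot\nabla_{A_0}U$ through any large circle. So (F2) gives, for each $n$,
\[
\limsup_{R'\to\infty}\frac1{R'}\int_{R'<|x|<2R'}|U|^2\leq2\Im\jb{U,g}.
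\]
Outside the support of $g$ we have $(H_0-1)U=0$, and $\|U\|^2_{L^2(P)}\lesssim|P|^{-1}$ for $|P|\geq2L$ by \eqref{G0}. Lemma \ref{l:mor} ii), applied to $U$, gives for $R\geq100L$ and $L$ large
\[
\frac1R\int_{R<|x|<2R}|U|^2\lesssim\Im\jb{U,g}+R^{-1}.
\]
On this annulus $4u=4U+\cG_0h-2f$. Letting $n\to\infty$ and using \eqref{rest}, we find $E(R)\lesssim\delta_L+\delta_L^2+R^{-1}$ for $R\geq100L$. Thus $E(R)\to0$.
\end{proof}

\begin{Lemma}\label{l:G}
The bounds \eqref{G0} also hold for $G$.
\end{Lemma}

\begin{proof}
Put $\cT(k)=T+T\cG(k)T$. By \eqref{T} and Lemma \ref{l:lap}, $\sum_{P,Q}\|\cT(k)_{PQ}\|\lesssim1$ for each $k\in J$. Fix $k_0\in J$ and put $\Theta(k)=\cG_0(k)-\cG_0(k_0)$. From \eqref{resid3},
\begin{equation}\label{Tmatrix}
\cG=\cG_0+\cG_0\cT\cG_0,\qquad\cT(k)=\cT(k_0)+\cT(k_0)\Theta(k)\cT(k).
\end{equation}
These products converge absolutely, since matrices with bounded blocks alternate with matrices with summable blocks.

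Let $I=J\cap[k_0-\delta,k_0+\delta]$. We have $\|k-k_0\|_{W(I)}\lesssim\delta$ and
\[
\Theta(k)=(k-k_0)\int_0^1\cG_0'\big(k_0+t(k-k_0)\big)\,dt .
\]
Affine changes of variable preserve the Wiener norm, so Lemma \ref{l:G0} gives
\[
\|\Theta_{PQ}\|_{W(I)}\lesssim\min\big\{\jb{P-Q}^{-1/2},\,\delta\jb{P-Q}^{1/2}\big\}\leq\delta^{1/2}.
\]
For $\delta=\delta(M)$ small, iteration of the second identity in \eqref{Tmatrix} yields $\sum_{P,Q}\|\cT_{PQ}\|_{W(I)}\lesssim1$. A partition of unity in $k$ and the first identity now give
\begin{equation}\label{flat}
\sup_{P,Q}\|\cG_{PQ}\|_W\lesssim1 .
\end{equation}

To recover the decay, fix $P\neq Q$ and put $L=|P-Q|$. Let $\theta$ be the function equal to $\min\{1,|P'-Q|/L\}$ on each square $P'$. By \eqref{resid3},
\[
[\theta,\cG]=(1+\cG T)[\theta,\cG_0](1+T\cG)+\cG[\theta,T]\cG .
\]
Every block of $[\theta,\cG_0]$ is $O(L^{-1/2})$ in $W$, and the norms of the blocks of $[\theta,T]$ have sum $O(L^{-1})$. Since $[\theta,\cG]_{PQ}=\cG_{PQ}$, estimate \eqref{flat} gives $\|\cG_{PQ}\|_W\lesssim L^{-1/2}$.

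Finally, difference quotients in \eqref{resid3} give $\partial_k\cG=(1+\cG T)(\partial_k\cG_0)(1+T\cG)$. The decay just proved, \eqref{T}, and the inequality $\jb{x+y}\leq2\jb x\jb y$ yield $\|\partial_k\cG_{PQ}\|_W\lesssim\jb{P-Q}^{1/2}$. The same bounds follow for $G=z^{-2}(\cG-z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
By scale invariance we may take $\lambda=1$. Let $\chi\in C_c^\infty((\frac14,4))$ equal $1$ on $[\frac12,2]$. By Lemma \ref{l:G},
\[
\frac{k}{\pi i}\chi(k)e^{2k^2}\big(G(k)-G(k)^*\big)_{PQ}=\int e^{-ik\tau}\,\Psi_{PQ}(\tau)\,d\tau,
\]
where
\[
\int\big(\jb{P-Q}+|\tau|\big)\|\Psi_{PQ}(\tau)\|\,d\tau\lesssim\jb{P-Q}^{1/2}.
\]
By Stone's formula, the operator $S=e^{2H}F(\sqrt H)$ has blocks $\int\widehat F(\tau)\Psi_{PQ}(\tau)\,d\tau$. So $\|S_{PQ}\|$ is bounded by the right hand side of \eqref{kernel} with $d=\jb{P-Q}$.

Now $F(\sqrt H)=e^{-H}Se^{-H}$, and (F1) gives
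\[
|F(\sqrt H)(x,y)|\lesssim\sum_{P,Q}e^{-|x-P|}\,\|S_{PQ}\|\,e^{-|Q-y|}.
\]
Replacing $\jb{P-Q}$ by $\jb{x-y}$ costs a factor polynomial in $|x-P|$ and $|Q-y|$. This proves \eqref{kernel}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:wave}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By interpolation with the $L^2$ conservation it is enough to treat $p=\infty$. By duality and scaling we may take $t=1$. Write $1=\zeta_0(k)+\sum_{j\geq1}\zeta(2^{-j}k)$ on $[0,\infty)$, with $\zeta_0$ supported in $[0,2]$ and $\zeta$ smooth and supported in $[\frac12,2]$.

The operator $e^{-iH}\zeta_0(\sqrt H)$ has the form $e^{-H}Se^{-H}$ with $S$ bounded on $L^2$. By (F1) it maps $L^1$ to $L^\infty$.

For the other terms apply Theorem \ref{thm:kernel} with $\lambda=2^j$ and $F(k)=e^{-i\lambda^2k^2}\zeta(k)$. Van der Corput's lemma gives $|\widehat F|\lesssim\lambda^{-1}$. Two integrations by parts give $|\widehat F(\tau)|\lesssim\lambda^{-4}$ for $|\tau|\leq\lambda^2/2$. With $r_j=4^{-j}\jb{2^j(x-y)}$ we obtain
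\[
\big|e^{-iH}\zeta(2^{-j}\sqrt H)(x,y)\big|\lesssim\frac{r_j^{1/2}}{1+r_j}+4^{-j}.
\]
Since $r_{j+1}\leq r_j/2$, the sum over $j$ is bounded uniformly in $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wave}]
By \eqref{kernel},
\[
\|F(\lambda^{-1}\sqrt H)\|_{L^1\to L^\infty}\lesssim\lambda^2\sup_\tau\jb\tau^{-1/2}|\widehat F(\tau)| .
\]
For the wave flow $\widehat F(\tau)=\widehat\zeta(\tau+\lambda t)$, which gives the first estimate.

For the Klein--Gordon flow put $L=|t|\lambda^2/\jb\lambda$. On $[\frac12,2]$, the first and second derivatives of the phase $t\jb{\lambda k}$ have sizes $L$ and $L/\jb\lambda^2$. Hence $|\widehat F|\lesssim\jb\lambda L^{-1/2}$ everywhere, and $|\widehat F(\tau)|\lesssim L^{-1}$ for $|\tau|\leq cL$. The supremum is $O(\jb\lambda/L)$, as required.

Finally, $|\widehat F|\leq\|F\|_{L^1}$ in \eqref{kernel} gives absolute continuity on $(0,\infty)$ and the bound for the density. Zero is not an eigenvalue, by the diamagnetic inequality.
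\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{Theorem}{0}

\begin{Lemma}\label{l:approx}
Assume \eqref{hyp}. Then $\mathcal D$ is dense in $L^2$, and there are regular pairs satisfying \eqref{hyp} whose operators converge to $H$ in the strong resolvent sense.
\end{Lemma}

\begin{proof}
Put $B_n=\eta_{1/n}*(1_{|x|<n}B)$ and define $V_n$ likewise. Then $A_n\to A$ in $L^{4/3}_{\rm loc}$ and $V_n\to V$ in $L^1$. By Mosco's theorem \cite{Mo}, strong resolvent convergence follows from two properties of the forms:
\begin{itemize}
\item[a)] $q(u)\leq\liminf q_n(u_n)$ whenever $u_n\rightharpoonup u$ in $L^2$;
\item[b)] each $u$ in a dense subset of $\mathcal D$, for the form norm, is an $L^2$ limit of functions $u_n$ with $q_n(u_n)\to q(u)$.
\end{itemize}

For a), assume that $q_n(u_n)$ is bounded. Then $u_n\rightharpoonup u$ in $L^4$, so $\nabla_{A_n}u_n\rightharpoonup\nabla_Au$. Also $u_n$ is bounded in $W^{1,1}_{\rm loc}$, so a subsequence converges almost everywhere. Weak lower semicontinuity and Fatou's lemma give a).

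For b), truncation of $|u|$ and a cutoff reduce us to a bounded $u$ supported in a disc $D$. Let $\varphi_\pm$ be the Green potentials in $4D$ of $1_{2D}B_\pm$, and let $\varphi_{\pm,n}$ be those of the mollified measures. On $D$, the fields $A_n+\nabla^\perp(\varphi_{+,n}-\varphi_{-,n})$ converge uniformly to the smooth field $A+\nabla^\perp(\varphi_+-\varphi_-)$. By superharmonicity $\varphi_{\pm,n}\leq\varphi_\pm$, and $\varphi_{\pm,n}\to\varphi_\pm$ almost everywhere.

Fix $L>0$, and put $v_n=\min(\varphi_{\pm,n},L)$ and $v=\min(\varphi_\pm,L)$. Testing the equation for $\varphi_{\pm,n}$ with $v_n$ gives $\|\nabla v_n\|^2\leq LM$. Hence $v_n\rightharpoonup v$ in $H^1_0(4D)$. Since $v-v_n\geq0$ and $v+v_n$ is superharmonic, $\|\nabla v_n\|\leq\|\nabla v\|$. So the convergence is strong. Put
\[
\omega=(1-\varphi_+/L)_+(1-\varphi_-/L)_+,
\]
and define $\omega_n$ likewise. We have shown that $\omega_n\to\omega$ in $H^1(D)$ and $\omega_nA_n\to\omega A$ in $L^2(D)$. Thus $\omega u\in H^1\cap L^\infty$, and $\omega_n\omega u$ is a sequence as in b) for $\omega^2u$.

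As $L\to\infty$ we have $\omega\to1$ almost everywhere and $\|\nabla\omega\|^2\lesssim M/L$. So $\omega^2u\to u$ in the form norm, which proves b). Finally $\omega\psi\in\mathcal D$ for every $\psi\in C_c^\infty(D)$, so $\mathcal D$ is dense in $L^2$.
\end{proof}

If $B$ consists of finitely many atoms, $\omega$ vanishes near each of them. The proof then shows that smooth functions with compact support away from the atoms form a core for $q$, as asserted in Application 1.

\end{document}
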